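\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\pr}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\title{On the Zero Viscosity Limit at Borderline Onsager Regularity\\ under Smooth Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Onsager proposed that turbulent energy dissipation survives the limit of zero viscosity, and that it is then carried by weak Euler solutions with one third of a derivative. We construct an example of this scenario in which the fluid is driven by smooth forces. For every small viscosity we find a smooth, time-periodic solution of the $3D$ Navier--Stokes equations on the torus. The velocities are uniformly bounded, the forces converge in $C^\infty$, and the mean dissipation is bounded away from zero. The family is strongly precompact. Each of its limits is a locally dissipative Euler flow whose increments obey, in $L^3$, the borderline estimate that Isett obtained by convex integration.

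The cascade is performed by rows of vortex pairs that hold their position against a uniform stream. These rows solve the Euler equations by themselves, so the force has almost nothing to do at small scales.
\end{abstract}

\section{Introduction}

We study the incompressible Navier--Stokes equations
\begin{equation}\label{NS}\tag{NS}
\pr_t u+u\cdot\nb u+\nb p=\nu\Delta u+f,\qquad \operatorname{div}u=0
\end{equation}
on $\R\times\T^3$, where $\T=\R/2\pi\Z$, as the viscosity $\nu$ tends to zero. For a function that is $2\pi$-periodic in time, $\langle\cdot\rangle$ denotes its mean over space and one period.

The theories of Kolmogorov \cite{K41} and Onsager \cite{Ons} describe a fluid that is stirred at large scales and has reached a permanent regime. They make three assertions about the limit $\nu\to0$. The energy stays bounded while the mean dissipation $\nu\langle|\nb u|^2\rangle$ stays positive. The limiting motion is a weak solution of the Euler equations that dissipates energy. Its velocity increments over a distance $|h|$ have size $|h|^{1/3}$ in the cubic mean. We refer to \cite{DF,CTV,Dri} for mathematical formulations.

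The inviscid part of this picture is well understood. Weak Euler solutions with more than $1/3$ of a derivative in $L^3$ satisfy the energy balance \cite{CET,CCFS}. Convex integration, brought to this problem by De Lellis and Sz\'ekelyhidi \cite{DLS}, gives solutions that violate it at every lower exponent \cite{Is18,BDSV,NV,GKN}. In \cite{Is} Isett constructed non-conservative solutions with the borderline modulus of continuity
\begin{equation}\label{modulus}
\omega_B(|h|)=|h|^{\frac13-B\sqrt{\frac{\log\log|h|^{-1}}{\log|h|^{-1}}}},
\end{equation}
and he singled out the question of whether dissipative Euler flows are zero viscosity limits. Buckmaster and Vicol \cite{BV} obtain H\"older continuous Euler flows as limits of weak Navier--Stokes solutions, but those solutions are not known to satisfy the energy inequality.

For classical solutions, Bru\`e and De Lellis \cite{BDL} gave the first example of non-vanishing dissipation. Examples at or near Onsager-critical regularity appear in \cite{BCCDS,CP}; see also \cite{JS,Li}. The closest work to ours is that of Cheskidov \cite{Ch}, who treats long time averages by means of time-periodic solutions. In all of these constructions the cascade is carried out by the force, which creates and removes the eddies of each size. The forces are controlled at best in H\"older spaces of exponent less than one.

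Our main result realizes the three assertions together, with forces that are uniformly smooth.

\begin{thm}\label{thm:main}
There are constants $\nu_0,B,C>0$ and a smooth, divergence free force $f$, $2\pi$-periodic in time, with the following property. For every $0<\nu<\nu_0$ there is a smooth solution $(u^\nu,p^\nu)$ of \eqref{NS} with force $f^\nu$, $2\pi$-periodic in time, such that:
\begin{enumerate}
\item[(a)] $\|f^\nu-f\|_{C^k_{t,x}}\le C_{k,\ep}\,\nu^{1-\ep}$ for every $k\ge0$ and $\ep>0$.
\item[(b)] $\|u^\nu\|_{L^\infty}\le C$ and $\nu\langle|\nb u^\nu|^2\rangle\ge 1/40$.
\item[(c)] Every sequence $\nu\to0$ has a subsequence along which $(u^\nu,p^\nu)\to(u,p)$ in $L^r_{t,x}$ for all $r<\infty$, and $\nu|\nb u^\nu|^2$ converges weakly to a nonzero measure $\mathcal D\geq0$. The limit is a weak solution of the Euler equations with force $f$, and
\[
\pr_t\frac{|u|^2}2+\operatorname{div}\Big(\Big(\frac{|u|^2}2+p\Big)u\Big)=f\cdot u-\mathcal D .
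\]
The measure $\mathcal D$ is supported in $\{x_2\in Z\}$, where $Z$ is a compact set of Hausdorff dimension zero.
\item[(d)] Every such limit satisfies
\[
\big\langle|u(t,x+h)-u(t,x)|^3\big\rangle^{1/3}\le C\,\omega_B(|h|),\qquad 0<|h|\le10^{-2}.
\]
In particular, $u\in L^3_tB^\alpha_{3,\infty}$ for every $\alpha<1/3$.
\end{enumerate}
\end{thm}

We point out the following features.
\begin{itemize}
\item The Fourier coefficients of the forces decay faster than any power, uniformly in $\nu$. Energy enters at large scales, and the nonlinear term carries it to the viscous scale.
\item The solutions are periodic, so (b) is a statement about infinite time averages. It shows that the upper bound of Doering and Foias \cite{DF}, in the form for time-dependent forces given in \cite{Ch}, has the right order for forces in a compact subset of $C^\infty$.
\item The convergence is strong, so no Reynolds stress remains in the limit. The exponent $1/3$ in (d) cannot be raised, by \cite{CET}.
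\item The dissipation lies on a set of codimension one, as it does for a shock. This is an extreme case of the intermittency discussed in \cite[Theorem 2]{Is}.
\end{itemize}

The theorem does not settle Isett's question in its strongest form. The equations are forced, and $f^\nu$ depends on $\nu$, although only by a smooth term of size $\nu^{1-o(1)}$. The estimate in (d) is in $L^3$ rather than $L^\infty$, and it is proved for the limit rather than uniformly in $\nu$. We make no claim of stability. The dependence of the force on $\nu$ can be removed if one gives up periodicity and lets the averaging times depend on the viscosity.

\begin{thm}\label{thm:fixed}
Let $\nu_j\to0$ with $0<\nu_j<\nu_0$. There is a single force on $[0,\infty)\times\T^3$, bounded together with all its derivatives, for which the solution $u_j$ of \eqref{NS} with viscosity $\nu_j$ and $u_j(0)=0$ is global and smooth. For each $j$ there are arbitrarily large $T$ such that, with normalized measure on $\T^3$ and $C$ independent of $j$,
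\[
\frac1T\int_0^T\|u_j\|_{L^2}^2\,dt\le C,\qquad \frac{\nu_j}T\int_0^T\|\nb u_j\|_{L^2}^2\,dt\ge\frac1{50}.
\]
\end{thm}

We now describe the construction. As in \cite{JY,BDL}, the solutions have the form $u=(v,\theta)$ and do not depend on $x_3$, so $\theta$ is a passive scalar for the planar flow $v$. The difficulty is that $v$ must mix on arbitrarily short time scales, while a smooth force can hardly act on small eddies.

Our first point is that eddies need not be switched on and off. We take $v$ to be a uniform stream crossed by thin rows of vortex pairs. Each row is an exact travelling wave of the Euler equations. A fluid particle passes it quickly and is left with a displacement, the drift of Darwin \cite{Dar}. The field of a row decays exponentially, so rows at a logarithmically large relative distance interact only through a force that is small in $C^\infty$.

Our second point is a recursive arrangement of the rows. A group of rows placed between two low-pass filters acts as a Fourier multiplier, and a succession of such groups is a low-pass filter with a lower cutoff. Only polylogarithmically many copies of each level are needed in the next, which leads to \eqref{modulus}. Building each scale from finer ones is the idea of iterated homogenization in \cite{AV}; see also the recursive dissipator of \cite{HR}. Alternating shears were used for anomalous dissipation in \cite{DEIJ}, and a spatial coordinate plays the role of time in \cite{Aiz,JS}.

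Our third point concerns viscosity. The force has to cancel $\nu\Delta v$, so $v$ can only contain frequencies up to $\nu^{-o(1)}$. From there the scalar is carried to the viscous scale by exponential stretching. We use randomly translated shears, as in \cite{Pie,BCZG}, and obtain a spectral gap by an argument modelled on the expanders of Margulis and Gabber--Galil \cite{GG}.

Section~\ref{sec:fixed} deduces Theorem~\ref{thm:fixed} from the construction. Sections~\ref{sec:not} and~\ref{sec:main} fix notation and state the Main Lemma. Sections~\ref{sec:rows}--\ref{sec:diss} construct the rows and prove the lemmas. Section~\ref{sec:iter} builds the Navier--Stokes solutions, and Section~\ref{sec:limit} passes to the limit and proves the borderline estimate.

\section{A single force acting on a fluid at rest}\label{sec:fixed}

The solutions of Theorem~\ref{thm:main} will have the following additional properties. They are independent of $x_3$, with $u^\nu=(v^\nu,\theta^\nu)$ and $f^\nu=(g^\nu,\phi)$. The function $\phi$ has mean zero and depends on neither $t$ nor $\nu$. Finally, $\nu\Delta v^\nu\to0$ in $C^\infty$.

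\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
The force will be independent of $x_3$, so every $u_j$ is global and smooth. We define it on consecutive time intervals, near whose endpoints it vanishes. Each interval is assigned an index $j$, and each index occurs infinitely often. On the $n$th interval, with $\nu=\nu_j$, we proceed as follows.

If the force is left off, the solution $u$ with viscosity $\nu$ tends to a constant, with all derivatives. If $\zeta(t)$ decreases from $1$ to $0$, then $\zeta u$ solves \eqref{NS} with force $\zeta'u+(\zeta^2-\zeta)u\cdot\nb u$. By waiting long enough and letting $\zeta$ vary slowly, we bring $u_j$ exactly to rest with a force of $C^n$ norm at most $1$.

Next let $s(t)$ increase slowly from $0$ to $1$, and let $\tau'=s$. The planar field $s(t)v^\nu(\tau(t))$ solves the Navier--Stokes equations with force
\[
s'v^\nu+s^2g^\nu+(s^2-s)\nu\Delta v^\nu ,
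\]
where $v^\nu$ and $g^\nu$ are evaluated at time $\tau(t)$. We apply this force, together with the vertical force $s\phi$. We take $s$ so slow that its first $n$ derivatives are bounded by $1$ and the first term has $C^n$ norm at most $1$.

Once $s=1$, the planar velocity is a time translate of $v^\nu$. The third component converges exponentially to the same translate of $\theta^\nu-\langle\theta^\nu\rangle$. By Theorem~\ref{thm:main}(b), both inequalities hold at some time $T\ge n$. We then switch the force off over one unit of time.

For each $k$, the $C^k$ norm of the force is bounded uniformly over the intervals with $n\ge k$, and only finitely many intervals remain.
\end{proof}

\section{Notation}\label{sec:not}

From now on we write $(x,y)$ for $(x_1,x_2)$. For $u=(v,\theta)$ and $f=(g,\phi)$ independent of $x_3$, the system \eqref{NS} becomes
\begin{align}
\pr_tv+v\cdot\nb v+\nb p&=\nu\Delta v+g,\qquad\operatorname{div}v=0,\label{planar}\\
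\pr_t\theta+v\cdot\nb\theta&=\nu\Delta\theta+\phi.\label{scalar}
\end{align}
The uniform stream $v=(0,1)$ preserves the \emph{labels}
\[
a=(a_1,a_2)=(t-y+x,\;t-y-x)\in\T^2 .
\]
All our fields will be functions of $(a,y)$. Equivalently, they are $2\pi$-periodic in $t$ and $x$ and invariant under $(t,x)\mapsto(t+\pi,x+\pi)$. We write $\theta(y)$ for the trace of $\theta$ at height $y$, viewed as a function of $a$.

The torus of labels carries normalized measure. We set $e_k=e^{ik\cdot a}$ and $|k|=\max(|k_1|,|k_2|)$, and we let $P_\mu$ be the projection onto the frequencies $|k|<\mu/2$. Operator norms without a subscript are taken on $L^2$, and a contraction is an operator of norm at most $1$. An operator is \emph{$\la$-periodic} if it commutes with translations by $(2\pi/\la)\Z^2$. Such an operator couples only frequencies that are congruent modulo $\la$. In particular,
\begin{equation}\label{diag}
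P_\la TP_\la\ \text{ is a Fourier multiplier whenever $T$ is $\la$-periodic.}
\end{equation}

\begin{defn}
A contraction $S$ on $L^2(\T^2)$ is a \textbf{$(\mu,\ep)$-filter} if $\|S-M\|\le\ep$ for some Fourier multiplier $M$ with $\|M\|\le1$ and $M=P_\mu M$.
\end{defn}

The frequencies, widths and number of levels of the construction are
\[
\la_q=\prod_{i=1}^qi^i,\qquad d_q=\frac{q^7}{\la_{q-1}},\qquad Q=Q(\nu)=\big\lfloor(\log\nu^{-1})^{2/5}\big\rfloor .
\]
We have $\log\la_q\sim\frac12q^2\log q$. Hence, for every fixed $N$, as $\nu\to0$,
\begin{equation}\label{params}
\nu\la_Q^N\to0,\qquad e^{-Q^3/4}+\la_Q^{-Q}=O(\nu^N).
\end{equation}
Constants $c,C$ never depend on $\nu$ or $q$, and $\nu$ is always sufficiently small.

\section{The Main Lemma}\label{sec:main}

The building block is a steady Euler flow on the cylinder $\T\times\R$.

\begin{prop}\label{prop:row}
There is a smooth function $\Psi$ on $\R^2$ such that $W=(-\pr_y\Psi,\pr_x\Psi)$ has the following properties.
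\begin{enumerate}
\item[(i)] $\Psi-(x-y)$ is $2\pi$-periodic in $x$ and equals $\pm c_0+O(e^{-|y|})$ as $y\to\pm\infty$, for a constant $c_0$.
\item[(ii)] $W\cdot\nb W+\nb p_W=0$ for a periodic function $p_W=O(e^{-|y|})$.
\item[(iii)] The zeros of $W$ on $\T\times\R$ form a finite, nonempty set, and they are nondegenerate.
\item[(iv)] $\Psi$ is harmonic for large $|y|$, and near every orbit of $W$ on which $y$ is unbounded.
\end{enumerate}
The bounds in (i) and (ii) hold for all derivatives.
\end{prop}

For large $L$ we cut off the exponential tails in (i) and (ii). This gives $\Psi_L,p_L$ that agree with $\Psi,p_W$ for $|y|\le L/4$ and equal $x-y\pm c_0$ and $0$ for $\pm y\ge L/2$. The corresponding velocity satisfies $W_L\cdot\nb W_L+\nb p_L=O(e^{-L/4})$ in every $C^k$.

\begin{defn}
A \textbf{row} of type 1 with frequency $\la\in\mathbb N$ and length $L$ is the field
\[
v=W_L\big(\la(x+t)+s_0,\ \la(y-y_c)\big)-(1,0)\qquad\text{on the slab }|y-y_c|\le L/\la,
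\]
with pressure $p_L$ evaluated at the same point. A row of type 2 is the mirror image of such a field under $x\mapsto-x$. A \textbf{gap} is a slab on which $v=(0,1)$ and $p=0$. A \textbf{screen} is a finite succession of adjacent rows and gaps, listed in order of increasing $y$. A \textbf{group} of size $K$ consists of $K$ adjacent rows with the same type, frequency and length, whose phases $s_0$ are chosen so that the stream functions $\Psi_L$ agree on common boundaries.
\end{defn}

A screen is smooth, divergence free and bounded by an absolute constant. On each row,
\begin{equation}\label{residual}
\|\pr_tv+v\cdot\nb v+\nb p\|_{C^k}\le C_k\la^{k+1}e^{-L/4},\qquad\|v\|_{C^k}\le C_k\la^k .
\end{equation}
At viscosity $\nu$ we use only rows with $\la\le\nu^{-1/2}$. Thus $v=(0,1)$ within distance $\sqrt\nu$ of the boundary of every row and gap.

Consider a single row or gap $y_0\le y\le y_1$, and extend $v$ by $(0,1)$. Given $(t,x,y)$ with $y\ge y_0$, run the backward diffusion
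\begin{equation}\label{sde}
dX_s=-v(t-s,X_s)\,ds+\sqrt{2\nu}\,d\mathsf B_s,\qquad X_0=(x,y),
\end{equation}
until the almost surely finite time $s_*$ at which it reaches height $y_0$. For a smooth function $\varphi$ on $\T^2$, let $\Theta_\varphi(t,x,y)$ be the expectation of $\varphi$ at the label of $(t-s_*,X_{s_*})$. This is a bounded solution of \eqref{scalar} with $\phi=0$ on $y>y_0$, and $\Theta_\varphi(y_0)=\varphi$.

The \textbf{transfer operator} of a gap is $\varphi\mapsto\Theta_\varphi(y_1)$. That of a row is $\varphi\mapsto(1-\iota)\Theta_\varphi(y_1)$, where $\iota=e^{-1/\sqrt\nu}$; this negligible factor makes it a contraction. The transfer operator of a screen is the composition of those of its parts, and we denote it by the same letter as the screen. A row of frequency $\la$ has a $\la$-periodic transfer operator. Translating a screen conjugates its transfer operator by a translation of labels.

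\begin{lem}[The Main Lemma]\label{lem:main}
There are integers $A$ and $q_0$ such that the following holds for small $\nu$ and $q_0\le q\le Q$. Let $S$ be a screen of width $d_{q+1}$ that is a $(\la_q,\ep)$-filter. Form the succession
\[
S,\ G_1,\ S,\ G_2,\ S,\ \dots,\ G_{2q^3},\ S,
\]
where the $G_i$ are groups of alternating type, with size $Aq^q$, frequency $\la_q$ and length $q^3$. Its width is less than $d_q$. After a final gap is added to make the width equal to $d_q$, the resulting screen is a $(\la_{q-1},\ep')$-filter with
\[
\ep'=(2q^3+1)\,\ep+2^{-q^3}.
\]
\end{lem}

The iteration runs from fine scales to coarse ones. It starts from the next lemma, which is where viscosity does its work.

\begin{lem}[The Dissipation Lemma]\label{lem:diss}
For small $\nu$ there is a screen $U$ of width $d_{Q+1}$ that is a $(\la_Q,\la_Q^{-3})$-filter. Its rows have length $Q^3$, and their frequencies are multiples of $\la_Q$ not exceeding $2\la_Q^9$.
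\end{lem}

\section{Constructing the Rows}\label{sec:rows}

We desingularize a periodic array of point vortex pairs. Results of this kind are classical \cite{Tur,SVS}; we give a direct proof of the version needed here.

\begin{proof}[Proof of Proposition~\ref{prop:row}]
Let $\omega_0\ge0$ be smooth, radial, nonincreasing, constant near the origin and supported in $\overline{B_1}$, with integral $2\pi$. Let $\psi_0$ be the radial solution of $\Delta\psi_0=\omega_0$ with $\psi_0(0)=0$. Then $\psi_0'>0$ for $r>0$, and $\omega_0=\Omega(\psi_0)$ for a smooth function $\Omega$ that is constant near $(-\infty,0]$ and vanishes on $[\psi_0(1),\infty)$.

Write $z=x+iy$, and let $\Gamma(z)=\frac1{2\pi}\log|2\sin(z/2)|$ be the Green function of the cylinder. Choose $z_*$ with $\cot z_*=2+2i$. For $z_0$ near $z_*$, small $\delta>0$, and $\psi$ near $\psi_0$ in $C^1(\overline{B_2})$, define the odd function
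\[
\Phi(z)=\int_{B_2}\big[\Gamma(z-z_0-\delta\zeta)-\Gamma(z+z_0+\delta\zeta)\big]\,\Omega(\psi(\zeta))\,d\zeta .
\]
Let $\mathcal J$ subtract from a function its first order Taylor polynomial at the origin. We solve
\begin{equation}\label{fixedpt}
\psi=\mathcal J\big[\Phi(z_0+\delta\,\cdot)\big]\qquad\text{in }C^1(\overline{B_2}).
\end{equation}
Since $\mathcal J$ removes constants, the right side is $\mathcal J\mathcal N\,\Omega(\psi)$ plus a term that is smooth up to $\delta=0$ and of size $O(\delta^2)$. Here $\mathcal N$ is the planar Newtonian potential. At $\delta=0$, the function $\psi_0$ is a solution, and the linearized operator is the identity minus a compact operator.

Suppose $\dot\psi=\mathcal J\mathcal N(\Omega'(\psi_0)\dot\psi)$, and extend $\dot\psi$ to $\R^2$ by this formula. Its angular modes solve
\[
\dot\psi_m''+r^{-1}\dot\psi_m'-m^2r^{-2}\dot\psi_m=\Omega'(\psi_0)\dot\psi_m
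\]
and are multiples of $r^{|m|}$ near $0$. Those with $|m|\le1$ vanish, because $\dot\psi(0)=0$ and $\nb\dot\psi(0)=0$. The function $\psi_0'$ solves the equation with $m=1$. So for $|m|\ge2$ the quotient $w=\dot\psi_m/\psi_0'$ satisfies
\[
(r\psi_0'^2w')'=(m^2-1)r^{-1}\psi_0'^2w ,
\]
and $w$ tends to zero at $0$ and at $\infty$. By the maximum principle $w=0$. The implicit function theorem now gives a solution $\psi=\psi_0+O(\delta^2)$ of \eqref{fixedpt}, depending continuously on $z_0$.

Put $b=-\nb\Phi(z_0)$ and $\Psi=\Phi+b\cdot(x,y)$. Since $\nb\mathcal N\omega_0(0)=0$, we have $b=2\pi\nb\Gamma(2z_0)+O(\delta)$, that is,
\[
b_1-ib_2=\tfrac12\cot z_0+O(\delta).
\]
The cotangent is a local diffeomorphism at $z_*$. By Brouwer's theorem we can choose $z_0=z_*+O(\delta)$ with $b=(1,-1)$. Property (i) follows from $\Gamma=|y|/4\pi+O(e^{-|y|})$.

By \eqref{fixedpt}, $\Delta\Psi=\delta^{-2}\Omega(\Psi-\Psi(z_0))$ in $B_{2\delta}(z_0)$. By oddness a similar equation holds in $B_{2\delta}(-z_0)$, and $\Psi$ is harmonic elsewhere on the cylinder. Hence $\Psi$ is smooth, and $\Delta\Psi\,\nb\Psi$ is the gradient of a function supported in the two discs. The identity $W\cdot\nb W=\nb|W|^2/2-\Delta\Psi\,\nb\Psi$ gives (ii). On the support of $\Omega(\psi)$ we have $\psi\le\psi_0(1)$, while $\psi>\psi_0(1)$ on $\pr B_2$. Thus orbits meeting the support of the vorticity stay in the discs, which proves (iv).

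It remains to check (iii) for small $\delta$. Fix a large $R$ and a small $r_0$. On $B_R$ the function $\Psi(z_0+\delta\,\cdot)-\Psi(z_0)$ converges to $\psi_0$ in $C^2$, so it has exactly one critical point, which is nondegenerate. For $R\delta\le|z-z_0|\le r_0$ we have $|W|\ge(2|z-z_0|)^{-1}-C>0$. The same holds near $-z_0$. Away from $\pm z_*$, the holomorphic function $(\pr_x-i\pr_y)\Psi$ converges uniformly to
\[
\frac{\sin z_*}{\cos z_*-\cos z}+\frac12\cot z_* .
\]
The zeros of this function solve $\cos z=(2-\cos^2z_*)/\cos z_*$. They are simple unless $\cos z_*\in\{\pm1,\pm2\}$, which is excluded because $\cos^2z_*=8i/(1+8i)$ is not real. Hurwitz's theorem completes the proof.
\end{proof}

\subsection{The drift across a row}

On the cylinder, $\Psi$ takes values in $\T$. Let $\Sigma\subset\T$ be its finite set of critical values, and put $\si(s)=\min\{\frac12,\dist(s,\Sigma)\}$. Fix $Y$ so that, for all large $L$, the second components of $W$ and $W_L$ exceed $1/2$ when $|y|\ge Y$. For $s\notin\Sigma$, the level set $\{\Psi_L=s\}$ consists of closed orbits in $|y|<Y$ and exactly one \emph{crossing orbit}, which runs from $y=-\infty$ to $y=+\infty$. By (iii) and the Morse lemma,
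\begin{equation}\label{morse}
\int_{\{\Psi=s,\,|y|\le Y\}}\frac{d\ell}{|W|}\le C\log\frac1{\si(s)},\qquad
\int_{\{\Psi=s,\,|y|\le Y\}}\frac{d\ell}{|W|^3}\le\frac C{\si(s)},\qquad |W|^2\ge c\,\si(\Psi).
\end{equation}

On crossing orbits, let $\tau$ be the time elapsed since the height $-L$. We claim that
\begin{equation}\label{tau}
|\nb\tau|\le C/\si(\Psi_L).
\end{equation}
Let $V=\nb\Psi_L/|\nb\Psi_L|^2$. The commutator $[W_L,V]$ annihilates $\Psi_L$, so it equals $\kappa W_L$, where $|\kappa|\le C|\nb W_L|/|W_L|^2$. Since $W_L\cdot\nb\tau=1$, we get $W_L\cdot\nb(V\cdot\nb\tau)=\kappa$. Integrating along the orbit and using \eqref{morse} and (i) bounds $V\cdot\nb\tau$ by $C/\si$. The derivative of $\tau$ along the orbit is $1/|W_L|$, and \eqref{tau} follows.

Write the time from $-L$ to $L$ on the level $s$ as $2L+D_L(s)$. For a row of type 1 and frequency $1$, the stream function is $a_1$ plus a constant on each side of the row, and this constant increases by $2c_0$ across it. Also $a_2=2(t-y)-a_1$. Put $H_L=-2D_L-2c_0$. It follows that a particle leaving a group of type 1 with label $a$ entered it with label
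\begin{equation}\label{shear}
\Big(a_1+\frac{2c_0K}\la,\ \ a_2+\frac K\la H_L(\la a_1+s_1)\Big),
\end{equation}
for a phase $s_1$. For type 2, exchange $a_1$ and $a_2$. Let $H$ be the corresponding function for the untruncated flow. By \eqref{morse}, \eqref{tau} and (i),
\begin{equation}\label{Hbounds}
|H_L|\le C\log(1/\si),\qquad|H_L'|\le C/\si,\qquad|H_L-H|\le Ce^{-L/4}.
\end{equation}

\begin{lem}\label{lem:H}
We have $\int_\T e^{i\rho H}ds\to0$ as $|\rho|\to\infty$. Moreover, there is an integer $K_0$ such that, whenever $|w|\ge1/4$, the Fourier coefficients of $e^{iK_0wH}$ with indices in any interval of length $2|w|$ have $\ell^2$ norm at most $1/10$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the set of $s$ for which the orbit coming from $y=-\infty$ reaches $y=+\infty$. It is open and contains $\T\setminus\Sigma$. It is not all of $\T$: otherwise the union of these orbits would be open and closed in the cylinder, and $W$ would have no zero. By (iv), $H$ is real analytic on $\mathcal G$. At an endpoint of a component of $\mathcal G$ we have $|H|\to\infty$, since a bounded crossing time would pass to the limit. Therefore $H'$ and $H''$ have only isolated zeros in $\mathcal G$.

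Given $\eta>0$, remove a set of measure $\eta$ so that what remains is a finite union of closed intervals in $\mathcal G$ on which $H'$ and $H''$ do not vanish. An integration by parts gives the first assertion. It also gives $r_\eta\in(0,1)$ such that
\[
\Big|\int_\T e^{i\rho(H(s+r)-H(s))}ds\Big|\le\eta+\frac{C_\eta}{1+|\rho r|},\qquad|r|\le r_\eta .
\]
Up to a constant, the integral is the Fourier transform at $r$ of the probability measure $m$ on $\Z$ given by the squared Fourier coefficients of $e^{i\rho H}$. Testing with a Fej\'er kernel gives
\[
m(I)\le\frac C{\bar r}\int_{-\bar r}^{\bar r}|\widehat m(r)|\,dr\qquad\text{for every interval with }|I|\le1/\bar r .
\]
Take $\rho=K_0w$ and $\bar r=r_\eta/(4|w|)$. Then $m(I)\le C\eta+C_\eta K_0^{-1}\log K_0$ whenever $|I|\le2|w|$. Choose $\eta$ small and then $K_0$ large.
\end{proof}

\section{Estimates for the Transfer Operators}\label{sec:transfer}

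\begin{lem}\label{lem:basic}
Let $T$ be the transfer operator of a row or gap $y_0\le y\le y_1$.
\begin{enumerate}
\item[(a)] $T$ is a positive contraction on $L^r$ for $1\le r\le\infty$.
\item[(b)] For a gap of width $\ell$, $T$ is a Fourier multiplier $F_\ell$ with
\[
|F_\ell(k)-1|\le C\nu\ell|k|^2,\qquad|F_\ell(k)|\le\exp\Big(-\frac\ell9\min\big\{\nu|k|^2,(|k|/\nu)^{1/2}\big\}\Big).
\]
If $\ell\ge\sqrt\nu$, then $|F_\ell(k)|\le e^{-\sqrt{|k|}/9}$ for $|k|\ge1/\nu$, and $\|F_\ell\|_{L^2\to L^\infty}\le C/\nu$.
\item[(c)] If $\theta$ is a smooth periodic solution of \eqref{scalar} with $\phi=0$ on $y_0\le y\le y_1+\sqrt\nu$, then $\|\theta(y_1)-T\theta(y_0)\|_\infty\le\nu^{20}\|\theta\|_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
For a periodic solution with $\phi=0$, the flux $\mathcal F=\int(v_2\theta-\nu\pr_y\theta)\,da$ does not depend on $y$. Where $v=(0,1)$, the mean $m(y)=\int\theta\,da$ satisfies $m-\nu m'=\mathcal F$.

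(a) Positivity and the $L^\infty$ bound are clear, and for a gap $T$ is convolution with a probability measure. For a row, take $\theta=\Theta_\varphi$ with $\varphi\ge0$. Since $m$ is bounded as $y\to\infty$, we have $m(y_1)=\mathcal F$. Near the lower boundary $m=\mathcal F+(m(y_0)-\mathcal F)e^{(y-y_0)/\nu}$, so $m(y_0+\sqrt\nu)\ge0$ gives $(1-\iota)\mathcal F\le m(y_0)$. This is the $L^1$ bound, and the rest follows by interpolation.

(b) Put $n=k_1+k_2$ and $j=k_1-k_2$. The bounded solution is proportional to $e^{i(nt+jx)-\gamma y}$, where $\nu\gamma^2+\gamma=in+\nu j^2$ and $\gamma_r=\operatorname{Re}\gamma\ge0$. Thus $F_\ell(k)=e^{-(\gamma-in)\ell}$. We have $|\gamma|\le C|k|$ and $\gamma-in=\nu(j^2-\gamma^2)$, which gives the first bound. Taking real and imaginary parts of the equation for $\gamma$, we find
\[
\gamma_r(1+\nu\gamma_r)(1+2\nu\gamma_r)^2\ge\nu(n^2+j^2)\ge2\nu|k|^2 .
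\]
The second bound follows by separating the cases $\nu\gamma_r\le1$ and $\nu\gamma_r>1$.

(c) Let $y_2=y_1+\sqrt\nu$, and let $\varpi$ be the periodic solution equal to $0$ at $y_0$ and to $1$ at $y_2$. By the maximum principle, $|\theta-\Theta_{\theta(y_0)}|\le2\|\theta\|_\infty\varpi$. For a gap, $\varpi\le e^{(y-y_2)/\nu}$. For a row, the flux of $\varpi$ is nonpositive, as one sees at $y_0$. Hence its mean is at most $e^{(y-y_2)/\nu}$ for $y\ge y_1-\sqrt\nu$. The interior parabolic estimate on cubes of side $\nu$ then gives $\varpi(y_1)\le C\nu^{-2}\iota$.
\end{proof}

Let $R$ denote composition with the map \eqref{shear}, with $H_L$ replaced by $H$.

\begin{lem}\label{lem:compare}
There is $c>0$ such that the transfer operator $G$ of any group satisfies
\[
\|(G-R)e_k\|_2\le CK^2\xi^c+CK\frac{|k|}\la e^{-L/4},\qquad\text{where }\ \xi=\Big(1+\frac{|k|}\la\Big)\sqrt{\nu\la L}.
\]
\end{lem}

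\begin{proof}
By \eqref{Hbounds}, the last term accounts for the difference between $H$ and $H_L$. Rescale space and time by $\la$, so that the viscosity becomes $\nu\la$, and pass to the frame in which the group is steady. Let $0<\eta\le1/2$.

Start at the top of one row, at a point where $\si(\Psi_L)\ge\eta/2$. By \eqref{morse}, the backward orbit reaches the bottom within time $2L+C\log(1/\eta)$. The Lipschitz constant of $W_L$ on the unit ball around the moving point has time integral at most $C\log(1/\eta)$. We apply Gronwall's inequality, and Markov's inequality for the maximum of the Brownian motion. Outside an event of probability $\eta$, the diffusion \eqref{sde} then stays within
\[
\delta=\eta^{-C_1}\sqrt{\nu\la L}
\]
of the orbit until one unit of time after the orbit exits, provided $\delta\le1/2$. The flow is uniform near the bottom of the row, so the two exit labels differ by at most $C\delta$.

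Now start at the top of the group with $\si(\Psi_L)\ge\eta$. This excludes a set of labels of measure $C\eta$. If $CK\delta\le\eta/2$, we can apply the previous paragraph $K$ times, because the stream function changes by at most $C\delta$ in each row. By \eqref{Hbounds}, the final label is within $CK^2\delta/\eta$ of its inviscid value, except with probability $K\eta$. In the original units, the resulting error for $e_k$ in $L^2$ is at most
\[
C\big(\sqrt\eta+K\eta+K\iota+K^2\eta^{-C_1-1}\xi\big).
\]
This bound is trivially true if $CK\delta>\eta/2$. Choose $\eta=\xi^{1/(C_1+2)}$; if this exceeds $1/2$, there is nothing to prove.
\end{proof}

\section{Proof of the Main Lemma}\label{sec:proofmain}

By Lemma~\ref{lem:H}, we may choose $A$ so that the mean of $e^{i\rho H}$ has modulus at most $1/4$ for $|\rho|\ge A/2$. The width of the succession is
\[
(2q^3+1)\frac{(q+1)^7}{\la_q}+\frac{4Aq^6}{\la_{q-1}},
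\]
which is less than $d_q$ for large $q$.

Let $G$ be one of the groups of type 1, and suppose $|k|<\la_q/2$ and $|k_2|\ge\la_{q-1}/2$. Up to a unimodular factor, $(Re_k,e_k)$ is the mean of $e^{i\rho H}$ with $\rho=Ak_2/\la_{q-1}$. In Lemma~\ref{lem:compare}, the first error term tends to zero with $\nu$ uniformly in $q\le Q$, by \eqref{params}. The second is at most $CAq^qe^{-q^3/4}$. Hence, for large $q_0$ and small $\nu$,
\begin{equation}\label{half}
|(Ge_k,e_k)|\le1/2 .
\end{equation}
The same holds for groups of type 2 when $|k_1|\ge\la_{q-1}/2$.

Replace each of the $2q^3+1$ copies of $S$ by its multiplier $M=P_{\la_q}M$. All factors are contractions, so the product changes by at most $(2q^3+1)\ep$. Each $G_i$ now appears as $P_{\la_q}G_iP_{\la_q}$, and by \eqref{diag} the product is a Fourier multiplier supported in $|k|<\la_q/2$. When $|k|\ge\la_{q-1}/2$, at least $q^3$ of its factors satisfy \eqref{half}. Truncating it to $|k|<\la_{q-1}/2$ therefore costs at most $2^{-q^3}$. \qed

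\section{Reaching the Viscous Scale}\label{sec:diss}

In this section we prove Lemma~\ref{lem:diss}. All groups have length $L=Q^3$ and the size $K_0$ given by Lemma~\ref{lem:H}. A \emph{step} of frequency $\la$ is a gap of width $C_2L/\la$ followed by such a group of frequency $\la$. We write $F$ for the transfer operator of this gap.

\begin{lem}\label{lem:mixer}
If the constant $C_2$ is large enough, then for small $\nu$ and every $\la\le2\la_Q^9$ there are steps $E_1,\dots,E_m$ of frequency $\la$, with $m\le C\log\nu^{-1}$, such that
\begin{equation}\label{mixer}
\|F(1-\Pi)E_m\cdots(1-\Pi)E_1\|\le\nu,\qquad\text{where }\Pi=P_{\la/2}.
\end{equation}
\end{lem}

\begin{proof}
Split the frequencies $|k|\ge\la/4$ into the sets $\mathcal A_1$, where $|k_1|\le|k_2|$, and $\mathcal A_2$, where $|k_2|<|k_1|$. We first show that a step $E^{(i)}$ of type $i$ satisfies
\begin{equation}\label{cone}
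\sum_{k'\in\mathcal A_i}|(E^{(i)}e_k,e_{k'})|^2\le\frac1{25}\qquad\text{for every }k\in\Z^2.
\end{equation}
Take $i=1$. The operator $R$ does not change $k_2$. If $|k_2|<\la/4$, then $Re_k$ has no component in $\mathcal A_1$. Otherwise that component has norm at most $1/10$, by Lemma~\ref{lem:H} with $w=k_2/\la$. By Lemma~\ref{lem:compare} and \eqref{params}, there is a constant $\xi_0>0$ such that \eqref{cone} holds when $\xi\le\xi_0$. If $\xi>\xi_0$, then $\nu|k|^2L/\la\ge\xi_0^2/4$. In that case Lemma~\ref{lem:basic}(b) gives $|F(k)|\le1/5$ for large $C_2$, and \eqref{cone} again follows.

Define matrices $\mathcal P_i(k',k)=|(E^{(i)}e_k,e_{k'})|^2$. Their row and column sums are at most $1$. By Schur's test they are contractions on $\ell^2(\Z^2)$, and \eqref{cone} gives $\|1_{\mathcal A_i}\mathcal P_i\|\le1/5$. Set
\[
\mathcal P=\tfrac12 1_{\mathcal A_1\cup\mathcal A_2}(\mathcal P_1+\mathcal P_2)
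=\tfrac12\big(1_{\mathcal A_2}\mathcal P_1+1_{\mathcal A_1}\mathcal P_2\big)+\tfrac12\big(1_{\mathcal A_1}\mathcal P_1+1_{\mathcal A_2}\mathcal P_2\big).
\]
The two terms in the first bracket have orthogonal ranges. Therefore
\[
\|\mathcal P\|_{\ell^2\to\ell^2}\le2^{-1/2}+\tfrac15<0.91 .
\]

Choose the steps independently, each with a uniformly random type and a uniformly random translation in $(t,x)$. Averaging over the translation removes all cross terms. So for any fixed $\varphi$, the expected squared Fourier coefficients of $(1-\Pi)E_j\varphi$ are given by $\mathcal P|\widehat\varphi|^2$. For $E=(1-\Pi)E_m\cdots(1-\Pi)E_1$ we obtain
\[
\mathbb E\sum_{|k|,|k'|\le1/\nu}|(Ee_k,e_{k'})|^2=\sum_{|k|,|k'|\le1/\nu}\mathcal P^m(k',k)\le C\nu^{-2}(0.91)^m .
\]
For a suitable $m\le C\log\nu^{-1}$, some realization makes the sum at most $\nu^4$. The operator $FE$ begins and ends with $F$, which has norm at most $e^{-1/(9\sqrt\nu)}$ on the frequencies $|k|>1/\nu$. This proves \eqref{mixer}.
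\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
Choose $J$ with $\la_Q^8\le2^J<2\la_Q^8$, and put $\mu_j=2^j\la_Q$ for $0\le j\le J$. Let $T_j=FE_m\cdots E_1$ be the screen given by Lemma~\ref{lem:mixer} at frequency $\mu_j$. Its width is at most $CQ^{11/2}/\mu_j$. The screen
\[
U=T_J\cdots T_1T_0T_1\cdots T_J
\]
thus has width less than $d_{Q+1}$. Adding a final gap does not affect the filter property, so it suffices to study $U$.

Let $\Lambda=\{|k|<\la_Q/4\}$, $\Lambda_j=\Lambda+\mu_j\Z^2$ and $\Lambda_{-1}=\Z^2$. Let $\Pi_*$ and $\Pi_j$ be the projections onto the frequencies in $\Lambda$ and $\Lambda_j$. The operator $T_j$ commutes with $\Pi_{j-1}$ and $\Pi_j$. The set $\Lambda_{j-1}\setminus\Lambda_j$ is invariant under $\mu_j\Z^2$ and does not meet $\{|k|<\mu_j/4\}$. On it the projections $1-\Pi$ in \eqref{mixer} act as the identity, so
\[
\|T_j(\Pi_{j-1}-\Pi_j)\|\le\nu .
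\]
Working outward from $T_0$, we may therefore replace every $T_j$ in $U$ by $T_j\Pi_j=\Pi_jT_j$, at a total cost of $(2J+1)\nu$.

Next we claim that
\begin{equation}\label{project}
\|T_J\Pi_J-\Pi_*\|\le C\la_Q^{-4}\log\nu^{-1}.
\end{equation}
Let $E$ be one of the factors $F,E_1,\dots,E_m$ of $T_J$. For $k\in\Lambda$ we have $|k|/\mu_J\le\la_Q^{-8}$. Since $H\in L^2$, Lemmas~\ref{lem:basic}(b) and~\ref{lem:compare} give $\|(E-1)e_k\|_2\le\eta:=C\la_Q^{-8}$. These vectors lie in different cosets modulo $\mu_J$, so $\|(E-1)\Pi_*\|\le\eta$. It follows that $\|T_J\Pi_*-\Pi_*\|\le(m+1)\eta$.

For a unit vector $\varphi$ in the range of $\Pi_*$ we have $\|E^*\varphi-\varphi\|_2^2\le2-2\operatorname{Re}(E\varphi,\varphi)\le2\eta$. Hence $\|\Pi_*E(1-\Pi_*)\|\le\sqrt{2\eta}$. On the range of $\Pi_J$, the projection $\Pi$ in \eqref{mixer} coincides with $\Pi_*$. Inserting $1-\Pi$ after each step, we get
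\[
\|T_J(\Pi_J-\Pi_*)\|\le m\sqrt{2\eta}+\nu ,
\]
which proves \eqref{project}.

Thus $U$ is within $\la_Q^{-3}$ of $\Pi_*U'\Pi_*$, where $U'$ is a $\la_Q$-periodic contraction. By \eqref{diag}, the latter operator is a Fourier multiplier of the required kind.
\end{proof}

\section{Iterating the Main Lemma}\label{sec:iter}

Increase $q_0$ so that $d_{q_0}\le1$ and $2^{1-q_0^3}\le1/20$, and put $\la_*=\la_{q_0-1}$. Set $S_{Q+1}=U$. For $q=Q,\dots,q_0$, obtain $S_q$ from $S_{q+1}$ by Lemma~\ref{lem:main}, using groups that do not depend on $\nu$. By downward induction, $S_q$ is a $(\la_{q-1},\ep_q)$-filter with
\begin{equation}\label{eps}
\ep_q\le2^{1-q^3}+\la_Q^{-3}\prod_{i=q}^Q(2i^3+1)\le2^{1-q^3}+\la_Q^{-2}.
\end{equation}
For each $i\ge q$, the screen $S_q$ ends with a copy of $S_i$ followed by gaps. Consequently
\begin{equation}\label{tails}
\|(1-P_{\la_{i-1}})S_q\|\le\ep_i\quad(q\le i\le Q),\qquad\|(1-P_{\la_Q})S_q\|\le\la_Q^{-3}.
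\end{equation}

\subsection{The planar flow and its force}

Let $(v^\nu,p^\nu)$ consist of the screen $S=S_{q_0}$ on $0\le y\le d_{q_0}$, followed by $Q$ further copies of $U$, and then a gap from $y_*=d_{q_0}+Qd_{Q+1}$ to $2\pi$. Extend it periodically in $y$, and define $g^\nu$ by \eqref{planar}.

The copies of $S_q$ inside $S$ occupy a set $Z_q$ of heights that does not depend on $\nu$. It consists of at most $q^{4q}$ closed intervals of length $d_q$. Thus $Z=\bigcap_qZ_q$ has Hausdorff dimension zero. Let $(v,p)$ be the field made of the groups of all levels $q\ge q_0$, equal to the uniform stream elsewhere. It is bounded, it is smooth for $y\notin Z$, and $(v^\nu,p^\nu)\to(v,p)$ boundedly and almost everywhere.

Let $g$ be the sum of the Euler residuals of all rows of $v$. Their supports are disjoint, so \eqref{residual} shows that $g$ is smooth and that
\[
\|g^\nu-g\|_{C^k}\le C_k\Big(\nu\la_Q^{9(k+2)}+\la_Q^{9(k+1)}e^{-Q^3/4}+\sum_{q>Q}\la_q^{k+1}e^{-q^3/4}\Big)\le C_{k,\ep}\,\nu^{1-\ep}.
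\]
The first term bounds $\nu\Delta v^\nu$. We move the gradient parts of $g^\nu$ and $g$ into the pressures, which preserves these statements.

Fix $\chi\in C_c^\infty(3,4)$ with integral $1$, and set
\[
\mathsf c=\cos(2\la_*x)=\cos\big(\la_*(a_1-a_2)\big),\qquad\phi=\chi(y)\,\mathsf c,\qquad f^\nu=(g^\nu,\phi),\qquad f=(g,\phi).
\]
This proves Theorem~\ref{thm:main}(a).

\subsection{The third component}

The period map of the homogeneous equation \eqref{scalar} is a strict contraction on functions of mean zero. So \eqref{scalar} has a smooth periodic solution $\theta=\theta^\nu$, unique up to a constant. We choose the constant so that $\theta(0)$ has mean zero. By uniqueness, $\theta$ shares the translation symmetries of $v^\nu$ and $\phi$, so the frequencies of $\theta(0)$ lie in $\la_*\Z^2\setminus\{0\}$. Then \eqref{eps} gives
\begin{equation}\label{tenth}
\|S\theta(0)\|_2\le\tfrac1{10}\|\theta(0)\|_2 .
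\end{equation}

Let $\beta_\nu$ be the bounded solution on $[y_*,\infty)$ of
\[
\beta_\nu'-\nu\beta_\nu''+4\nu\la_*^2\beta_\nu=\chi,\qquad\beta_\nu(y_*)=0.
\]
With $\beta(y)=\int_0^y\chi$, the maximum principle gives $|\beta_\nu-\beta|\le C\nu(y-y_*)$. We apply Lemma~\ref{lem:basic}(c) to each of the fewer than $\nu^{-1}$ rows and gaps below $y_*$, and to $\theta-\beta_\nu\mathsf c$ above $y_*$. This yields
\begin{equation}\label{traces}
\theta(y_*)=U^QS\,\theta(0)+O(e_\nu),\qquad\theta(y)=F_{y-y_*}\theta(y_*)+\beta_\nu(y)\,\mathsf c+O(e_\nu)
\end{equation}
in $L^\infty$ for $y_*\le y\le2\pi$, where $e_\nu=\nu^{10}(1+\|\theta\|_\infty)$. Since $\theta(2\pi)=\theta(0)$, we have
\begin{equation}\label{loop}
\theta(0)=T\theta(0)+\beta_\nu(2\pi)\,\mathsf c+O(e_\nu),\qquad T=F_{2\pi-y_*}U^QS .
\end{equation}

We claim that $\|T\|_{L^2\to L^\infty}\le C$; this is the purpose of the extra copies of $U$. Write $P=P_{\la_Q}$ and $P'=1-P$. By Bernstein's inequality, \eqref{eps} and \eqref{tails},
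\[
\|PS\|_{L^2\to L^\infty}\le C\la_*+C\sum_{i=q_0}^Q\la_i\ep_i\le C .
\]
Now expand
\[
U^QS=\sum_{i=0}^QU^{Q-i}P(UP')^iS+P'(UP')^QS .
\]
Both $P'U$ and $P'S$ have norm at most $\la_Q^{-3}$, and $U$ is a contraction on $L^\infty$. So the term with index $i\ge1$ maps $L^2$ to $L^\infty$ with norm at most $C\la_Q^{1-3i}$. After composition with $F_{2\pi-y_*}$, the last term does so with norm at most $C\nu^{-1}\la_Q^{-3Q}$, which tends to zero. The claim follows.

From \eqref{tenth}, \eqref{loop} and the claim we get
\begin{equation}\label{inlet}
\|\theta(0)\|_2\le\tfrac{10}9\|\mathsf c\|_2+C\nu+Ce_\nu,\qquad\|\theta(0)\|_\infty\le C+Ce_\nu .
\end{equation}
Formula \eqref{traces} extends the $L^\infty$ bound to $y_*\le y\le2\pi$, and the maximum principle extends it to $0\le y\le y_*$. Absorbing $e_\nu$, we conclude that $\|\theta^\nu\|_\infty\le C$.

Finally, $\|\theta(y_*)\|_2\le\frac19\|\mathsf c\|_2+o(1)$ by \eqref{tenth}, \eqref{traces} and \eqref{inlet}. We have $\|\mathsf c\|_2^2=\frac12$ and $\int\chi\beta=\frac12$. The energy identity and \eqref{traces} therefore give
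\[
\nu\langle|\nb\theta|^2\rangle=\langle\phi\,\theta\rangle=\frac1{2\pi}\Big(\frac12\|\mathsf c\|_2^2+\big(\theta(y_*),\mathsf c\big)\Big)+o(1)\ge\frac7{72\pi}+o(1).
\]
Since $7/(72\pi)>1/40$, the solution $u^\nu=(v^\nu,\theta^\nu)$ satisfies Theorem~\ref{thm:main}(b).

\section{The Limit and the Borderline Estimate}\label{sec:limit}

Call the groups and the final gap that Lemma~\ref{lem:main} adds to a copy of $S_q$ the \emph{pieces of level $q$}. Each lies immediately above a copy of $S_{q+1}$, and on each we have $v^\nu=v$ for small $\nu$. Together with the outer region $d_{q_0}<y<2\pi$, the pieces cover almost every height.

\subsection{Strong convergence}

Let $y_0$ be the bottom of a piece of level $q$. By Lemma~\ref{lem:basic}(c), \eqref{eps} and \eqref{tails},
\[
\|(1-P_{\la_{i-1}})\theta^\nu(y_0)\|_2\le C2^{-i^3}+o(1)\qquad\text{for each }i>q .
\]
So any sequence $\nu\to0$ has a subsequence along which all these traces converge in $L^2$. The limit $\varphi$ of $\theta^\nu(y_0)$ is bounded by $C$. Using Bernstein's inequality below frequency $\la_q$ and the tail bound above it, we find
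\begin{equation}\label{lip}
\|\nb\varphi\|_\infty\le C\la_q+C\sum_{i>q}\la_i^22^{-i^3}\le C\la_q .
\end{equation}
The operator $U^Q$ is within $Q\la_Q^{-3}$ of a multiplier bounded by $1$. Hence the same argument gives a Lipschitz limit for $\theta^\nu(y_*)$. By Lemma~\ref{lem:basic} and \eqref{traces}, $\theta^\nu$ now converges in $L^2$ on the outer region, on every gap, and on the uniform part of the flow at the bottom of every group.

Inside a group, almost every point lies on a crossing orbit or on a closed orbit. On the open set $\{\Psi_L\notin\Sigma\}$ each of these two conditions is open. Let $\theta$ and $\overline{\theta^2}$ be weak limits of $\theta^\nu$ and $(\theta^\nu)^2$. The velocity is smooth in the group, so $\theta$ is constant along trajectories and $\overline{\theta^2}$ is nonincreasing along them. The nonnegative function $\overline{\theta^2}-\theta^2$ vanishes at the bottom of the group, and therefore on the crossing orbits. There the convergence is strong, and $\theta$ is the value of $\varphi$ at the entry label.

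For the closed orbits, let $\zeta$ be a smooth function of $\Psi_L$ that vanishes near $\Sigma$, multiplied by the indicator function of the union of the closed orbits. Then $\zeta$ is smooth and $(\pr_t+v\cdot\nb)\zeta=0$. We test \eqref{scalar} with $\zeta^2\theta^\nu$ over one period and divide by $\nu$, obtaining
\begin{equation}\label{cacc}
\langle\zeta^2|\nb\theta^\nu|^2\rangle\le4\langle|\nb\zeta|^2(\theta^\nu)^2\rangle\le C\langle|\nb\zeta|^2\rangle .
\end{equation}
The equation bounds $\pr_t\theta^\nu$ in $L^2_tH^{-1}_x$, so the Aubin--Lions lemma gives strong convergence on the closed orbits along a further subsequence.

Thus $\theta^\nu\to\theta$ in measure, and hence in $L^r$ for all $r<\infty$. The dissipation $\nu\langle|\nb u^\nu|^2\rangle=\langle f^\nu\cdot u^\nu\rangle$ is bounded. We may therefore pass to the limit in \eqref{NS} and in its local energy identity, as in \cite{DR}. For $y\notin Z$, the field $v$ is a classical Euler solution and $\theta$ is a bounded solution of a transport equation with smooth coefficients. The energy identity holds there without a defect, so $\mathcal D$ is supported in $\{y\in Z\}$. This proves Theorem~\ref{thm:main}(c).

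\subsection{The increments of the limit}

Write $\delta_hu=u(t,\cdot+h)-u(t,\cdot)$. Since $u$ is bounded, we may assume that $\la_q\le|h|^{-1}<\la_{q+1}$ for some $q\ge q_0$. We will show that
\begin{equation}\label{S2}
\langle|\delta_hu|^2\rangle\le e^{Cq\log q}\,|h| .
\end{equation}
The set $Z_{q+1}$ has measure at most $e^{Cq\log q}|h|$. There are at most $e^{Cq\log q}$ pieces of level at most $q$, so the same bound holds for the $|h|$-neighborhood of their boundaries. On these sets we use the boundedness of $u$. On the outer region $u$ is Lipschitz. By \eqref{lip}, a gap of level $i\le q$ contributes at most $Cd_i\la_i^2|h|^2\le Ci^{i+7}|h|$.

It remains to treat a group of level $i\le q$, which has $K=Ai^i$ and $L=i^3$. Rescale by $\la_i$, so that the increment has length $\eta=\la_i|h|\le1$. In this paragraph, norms are averaged in $(t,x)$ and integrated in the rescaled height. By the coarea formula and \eqref{morse}, the distribution of $\Psi_L$ on the group has density at most $CK(L+\log(1/\si))$. Put $\mathcal L=L+\log(2/\eta)$. Let $\zeta$ be a smooth function of $\Psi_L$ that vanishes where $\si\le\eta/4$, equals $1$ where $\si\ge\eta/2$, and satisfies $|\nb\zeta|\le C/\eta$. Then
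\[
\|(1-\zeta)\theta\|_2^2\le CK\mathcal L\,\eta,\qquad\|\nb\zeta\|_2^2\le CK\mathcal L/\eta .
\]
On crossing orbits, the entry label is an affine function of $\Psi_L$ and the entry time. Hence \eqref{tau} and \eqref{lip} give $|\nb\theta|\le CK/\si$ there. On closed orbits we use \eqref{cacc}. Together these bounds give
\[
\|\nb(\zeta\theta)\|_2^2\le CK^3\mathcal L/\eta .
\]
The squared norm of the increment of $\theta$ is thus at most $CK^3\mathcal L\eta$. The same is true for $v$, whose rescaled gradient is bounded. Returning to the original height divides this by $\la_i$, so the group contributes at most $CK^3\mathcal L|h|\le e^{Cq\log q}|h|$. Summing over the pieces proves \eqref{S2}.

Since $\log|h|^{-1}\sim\frac12q^2\log q$, we have $q\log q\le C\sqrt{\log|h|^{-1}\,\log\log|h|^{-1}}$. Therefore
\[
\langle|\delta_hu|^3\rangle\le2\|u\|_\infty\langle|\delta_hu|^2\rangle\le C|h|\exp\Big(3B\sqrt{\log|h|^{-1}\,\log\log|h|^{-1}}\Big)=C\,\omega_B(|h|)^3
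\]
for a suitable $B$. Summing the resulting bounds for the Littlewood--Paley pieces gives $u\in L^3_tB^\alpha_{3,\infty}$ for every $\alpha<1/3$. This proves (d) and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
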